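\documentclass{amsart}
\usepackage[left=3cm,top=2.5cm,bottom=2.5cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,mathtools}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ms}[1]{\mathsf{#1}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Aut}{\mathrm{Aut}}
\DeclareMathOperator*{\Res}{Res}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Beyond Theta classes]{Generalized topological recursion beyond Theta classes: stable sections, polynomiality and arbitrary spectral curves}
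\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bouchard, Chidambaram, Giacchetto and Shadrin identified the correlators of generalized topological recursion on the $(r,s)$ spectral curve, for $1\le s\le r-1$, with descendant integrals of the $\Theta^{r,s}$-classes. We remove the restriction on $s$. For all $r,s\ge1$, the correlators are descendant integrals on a compactified moduli space of sections of $r$-th roots of $\omega_{\log}^{\otimes(s-r)}$. This one construction gives the $\Theta^{r,s}$-classes for $s<r$ and Witten's $r$-spin numbers for $s=r+1$, and it continues to $s\ge r+2$. We also prove that the suitably normalized correlators are polynomial in $r$. From these results we deduce an intersection-number formula for generalized topological recursion on every spectral curve, with no hypothesis on $dx$, $dy$ or the key points.
\end{abstract}

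\maketitle

\section{Introduction}

The correlators $\omega_{g,n}$ of the Eynard--Orantin topological recursion \cite{EO07} are generating functions of intersection numbers on $\Mbar_{g,n}$. This is Eynard's formula \cite{Eyn14,DOSS14}. It requires the zeros of $dx$ to be simple, and $dy$ to be holomorphic and non-zero there. The \emph{generalized topological recursion} of Alexandrov, Bychkov, Dunin-Barkowski, Kazarian and Shadrin \cite{ABDKS25} accepts arbitrary meromorphic forms $dx$ and $dy$, together with a finite set $\mc P$ of key points at which residues are taken. Where $dx$ is holomorphic, its local models are the \emph{$(r,s)$ spectral curves}
\begin{equation}\label{eq:rs}
\Sigma=\P^1,\qquad x=z^r,\qquad dy=z^{s-r-1}dz,\qquad B=\frac{dz_1dz_2}{(z_1-z_2)^2},\qquad \mc P=\{0\},
\end{equation}
with $r,s\ge1$ arbitrary. We normalize $dy$ rather than $y$ in order to include $s=r$, where $y=\log z$. Our sign convention is $\omega_{0,1}=-y\,dx$.

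A geometric meaning of the correlators of \eqref{eq:rs} is known in part of this range. For $s=r+1$ they are integrals of Witten's $r$-spin class (see \cite{CCGG24}), and for $s=r-1$ they are integrals of the classes of \cite{Nor23,CGG25}. The main theorem of Bouchard, Chidambaram, Giacchetto and Shadrin \cite{BCGS25} treats all $1\le s\le r-1$. The relevant class $\Theta^{r,s}$ is a multiple of the top Chern class of $R^1\pi_*L$, where $L$ is an $r$-th root of $\omega_{\log}^{\otimes(s-r)}$. Later work has studied the $\mc W$-constraints of these classes \cite{BBD26}, tautological relations for $s=r-1$ \cite{GJ26}, and the Bouchard--Eynard recursion on the same curves, which is in general a different theory \cite{CH26}. To our knowledge, no geometric interpretation has been given for $s\ge r+2$.

There are two obstacles. Once $s\ge r$, the root $L$ can have sections, so there is no top Chern class to take. Moreover, the first step of the recursion gives
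\begin{equation}\label{eq:03}
\omega_{0,3}=\frac1r\sum_{\substack{m_1,m_2,m_3\ge1\\ m_1+m_2+m_3=s}}\ \prod_{i=1}^3\frac{m_i\,dz_i}{z_i^{m_i+1}}.
\end{equation}
Since $\Mbar_{0,3}$ is a point, a formula of the shape found in \cite{BCGS25} only allows poles of order at most $r$ in $\omega_{0,3}$. For $s\ge r+2$ it therefore fails for every choice of classes on $\Mbar_{g,n}$, and the moduli space itself has to change.

\subsection*{All $(r,s)$ spectral curves}
We add a section of $L$ to the moduli problem and compactify. Let $\mc S_{g,n,0}$ parametrize twisted semistable curves with line bundles $L$ and $M$, where $\deg M=0$, an isomorphism $L^{\otimes r}\cong\omega_{\log}^{\otimes(s-r)}\otimes M^{\otimes\ell}$, and a section of $L\oplus M$, subject to a stability condition (Definition~\ref{def:S}). Here $\ell$ is an auxiliary positive integer. This stack is proper and has a virtual class. Each marking carries a cotangent class $\psi$ and primary classes $\phi_1,\dots,\phi_r$.

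\begin{introthm}[Generalized topological recursion for all $(r,s)$]\label{thm:A}
Let $r,s\ge1$ and $\ell\ge\max(1,s-r)$. For $n\ge1$ and $2g-2+n>0$, the correlators of generalized topological recursion on \eqref{eq:rs} are
\begin{equation}\label{eq:A}
\omega_{g,n}(z_1,\dots,z_n)=\sum_{\substack{k_1,\dots,k_n\ge0\\ a_1,\dots,a_n\in[r]}}\ \int_{[\mc S_{g,n,0}]^{\vir}}\prod_{i=1}^n\phi_{a_i}\psi_i^{k_i}\ \prod_{i=1}^n r^{-k_i}d\xi_{k_i,a_i}(z_i),
\end{equation}
where $d\xi_{k,a}(z)=(rk+a)!^{(r)}\,z^{-rk-a-1}dz$.
\end{introthm}

For $s<r$, the stack $\mc S_{g,n,0}$ is the moduli space of twisted spin curves, and \eqref{eq:A} is the theorem of \cite{BCGS25} (Proposition~\ref{prop:theta}). For $s=r+1$ it expresses Witten's $r$-spin numbers through an ordinary virtual class, with no use of the potential $x^r$. The descendant potential is a KP tau function for all $(r,s)$, and it is an $r$-KdV tau function exactly when $s\le r+1$ (Corollary~\ref{cor:KP}).

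The stack is an instance of the $\omega_{\log}$-twisted quasimaps of Fan--Jarvis--Ruan \cite{FJR18}. The idea of compactifying the sections of an $r$-spin bundle appears in the work of Chen--Janda--Ruan--Sauvaget \cite{CJRS22}, who recover Witten's class from a reduced virtual class on a logarithmic compactification.

As in \cite{BCGS25}, the proof degenerates a curve to which Eynard's formula applies. Their deformation $x=z^r-t\log z$ does not suffice when $s>r$, because the origin remains a special point. We use
\begin{equation}\label{eq:mirror}
x=z^r+Qz^{-\ell}-t\log z
\end{equation}
instead. The extra term is the mirror image of the compactification. For $dy=dz/z$, the recursion on such curves is known to compute Gromov--Witten invariants of orbifold projective lines \cite{FLZ17,Tan17,Lan25}. We show that multiplying $dy$ by $z^q$ corresponds to twisting by $\omega_{\log}^{\otimes q}$.

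\subsection*{Polynomiality}
The second result ties all the curves with a given $s$ to the $\Theta$-classes. It includes those with $r\le0$, where $dx$ has a pole.

\begin{introthm}[Polynomiality]\label{thm:B}
Fix $s\ge1$, $g\ge0$ and positive integers $m_1,\dots,m_n$, with $n\ge1$ and $\sum_i m_i=s(2g-2+n)$. For $r\in\Z$, let $\Pi(r)$ be the coefficient of $\prod_i z_i^{-m_i-1}dz_i$ in the correlator $\omega_{g,n}$ of the curve $dx=z^{r-1}dz$, $dy=z^{s-r-1}dz$, with $\Sigma$, $B$ and $\mc P$ as in \eqref{eq:rs}. Then $\Pi$ is a polynomial function on all of $\Z$, and
\[
\Pi(r)=(s-r)^{2g-2+n}\,m_1\cdots m_n\int_{\Mbar_{g,n}}\Theta^{r,s}_{g,n}(m_1,\dots,m_n)\qquad\text{for } r>s(2g-2+n).
\]
\end{introthm}

Thus every integral in Theorem~\ref{thm:A} is obtained by interpolation from $\Theta$-integrals without $\psi$-classes. For instance, the Witten--Kontsevich numbers come from the primary $\Theta^{r,3}$-integrals by setting $r=2$.

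\subsection*{Arbitrary spectral curves}
Call a key point \emph{tame} if $dx$ is holomorphic there, and $dy$ has either at most a simple pole or no residue.

\begin{introthm}[Eynard's formula for generalized topological recursion]\label{thm:C}
Let $(\Sigma,dx,dy,B,\mc P)$ be any spectral curve, and let $n\ge1$ and $2g-2+n>0$.
\begin{enumerate}
\item If all key points are tame, then $\omega_{g,n}$ is the finite sum over stable graphs \eqref{eq:graph}, whose vertex weights are combinations of the integrals in Theorem~\ref{thm:A}.
\item In general, choose a local coordinate $z$ centred at each key point and replace $(dx,dy)$ by $(z^Ndx,z^{-N}dy)$ near it. For $N\gg0$, the sum \eqref{eq:graph} for the new data involves only primary integrals of $\Theta$-classes, and it is a polynomial in $N$. The constant term of this polynomial is $\omega_{g,n}$.
\end{enumerate}
\end{introthm}

Formulas of the first kind were known for simple regular points \cite{Eyn14,DOSS14}, for Bessel points \cite{CN19}, and for points with $s=r+1$ \cite{BKS24}. The device of taking a constant term is modelled on Pixton's formula \cite{JPPZ17}; see also \cite{PPZ19}. Our results concern integrals rather than cohomology classes. At key points that are not tame, the formula is obtained by interpolation, and we do not construct a single moduli space for them.

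\subsection*{Notation}
We put $[n]=\{1,\dots,n\}$ and $(rk+a)!^{(r)}=a(a+r)\cdots(a+rk)$ for $a\in[r]$. Bernoulli polynomials are denoted by $\ms B_d$. The symbol $[f]_+$ stands for the part of a Laurent series with non-negative exponents.

\section{Topological recursion and Eynard's formula}

This section states the known results on topological recursion that we use.

\subsection{Generalized topological recursion}
A spectral curve consists of a Riemann surface $\Sigma$, non-zero meromorphic forms $dx$ and $dy$, a symmetric bidifferential $B$ whose only pole is a double pole on the diagonal with biresidue $1$, and a finite set $\mc P$ of special points. Here a point has \emph{type} $(r,q)$ if $dx$ and $dy$ have orders $r-1$ and $q-1$ at it. It is \emph{special} if $r+q>0$ and $(r,q)\ne(1,1)$. The correlators are symmetric, $\omega_{0,2}=B$, and for $2g-2+n>0$
\begin{equation}\label{eq:rec}
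\omega_{g,n}(z_1,\dots,z_n)=\sum_{o\in\mc P}\Res_{z=o}\ \bar\omega_{g,n}(z,z_2,\dots,z_n)\int^{z}B(\cdot,z_1).
\end{equation}
Our correlators are $(-1)^n$ times those of \cite{ABDKS25}. Multiplying $dx$ or $dy$ by a constant $c$ multiplies $\omega_{g,n}$ by $c^{2-2g-n}$. We need three further facts.

\begin{enumerate}
\item[(T1)] Write $dx=X\,dz$ and $dy=Y\,dz$ in a local coordinate. Then $\bar\omega_{g,n}$ is a universal polynomial in $(XY)^{\pm1}$, the ratios $X^{(k)}/X$ and $Y^{(k)}/Y$, and derivatives of the $\omega_{g',n'}$ with $0\le 2g'-2+n'<2g-2+n$, with some arguments set equal to $z$. On the diagonal, $B$ is replaced by $B-dz_1dz_2/(z_1-z_2)^2$.
\item[(T2)] If all key points have type $(2,1)$, the correlators are those of Eynard--Orantin \cite[Theorem~2.15]{ABDKS25}.
\item[(T3)] Let $dx$ and $dy$ depend holomorphically on parameters. Suppose that they are holomorphic and non-vanishing on the boundary of a fixed finite union of disjoint discs, and that $\mc P$ is the set of all special points in these discs. Then the correlators, evaluated outside the closed discs, depend holomorphically on the parameters \cite[Theorem~5.3]{ABDKS25}.
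\end{enumerate}

Fact (T1) is read off from the definition in \cite[Section~2.3]{ABDKS25}. The expression given there is polynomial in $X^{\pm1}$, $Y^{\pm1}$ and the derivatives of $X$ and $Y$. It is unchanged under $(X,Y)\mapsto(cX,c^{-1}Y)$, which is absorbed by rescaling its auxiliary variable $u$. By (T1), a point of type $(1,1)$ contributes nothing to \eqref{eq:rec}, so we allow such points in $\mc P$. This is how \eqref{eq:rs} is read for $(r,s)=(1,2)$.

\subsection{Eynard's formula}
Suppose that all key points $p_\alpha$ have type $(2,1)$, and choose coordinates with $x=x(p_\alpha)+\zeta_\alpha^2/2$. For $\theta=\sum_{k\ge0}\theta_k\zeta_\alpha^kd\zeta_\alpha$, put
\[
\ms G_\alpha[\theta](u)=\sum_{k\ge0}(2k-1)!!\,\theta_{2k}u^k .
\]
This is the asymptotic expansion of $(2\pi u)^{-1/2}\int e^{-(x-x(p_\alpha))/u}\theta$, and it satisfies $\ms G_\alpha[f\,dx]=u\,\ms G_\alpha[df]$. Let $\epsilon_\alpha(u;z)=\sum_{k\ge0}(2k+1)!!\,u^k\zeta_\alpha^{-2k-2}d\zeta_\alpha$, and define
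\[
W_\alpha(u;z)=\Res_{z'=p_\alpha}\epsilon_\alpha(u;z')\int^{z'}B(\cdot,z),\qquad
E_{\alpha\alpha'}(u,v)=\Res_{z=p_{\alpha'}}\epsilon_{\alpha'}(v;z)\int^zW_\alpha(u;\cdot).
\]
The form $W_\alpha$ has principal part $\epsilon_\alpha$ at $p_\alpha$ and no other pole.

\begin{theorem}[\cite{Eyn14,DOSS14}]\label{thm:Eyn}
The correlator $\omega_{g,n}$ is a sum over stable graphs $\Gamma$ of type $(g,n)$ whose vertices are coloured by the indices $\alpha$. The term of $\Gamma$ is $|\Aut\,\Gamma|^{-1}$ times the integral over $\prod_v\Mbar_{g(v),n(v)}$ of the product of the following factors:
\begin{itemize}
\item $W_\alpha(\psi;z_i)$ for the $i$-th leg;
\item $E_{\alpha\alpha'}(\psi,\psi')$ for each edge;
\item $\exp(\sum_{d\ge0}c_{\alpha,d}\kappa_d)$ for each vertex, where $\exp(-\sum_{d\ge0}c_{\alpha,d}u^d)=\ms G_\alpha[dy](u)$.
\end{itemize}
\end{theorem}

\section{Stable sections}

We now construct the moduli spaces and compare them with the $\Theta$-classes. We then determine their genus zero two-point function. Fix integers $r,\ell\ge1$ and $q\in\Z$.

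\subsection{The moduli space}
Twisted curves are balanced, and their markings are gerbes without a chosen section \cite{AGV08}. The classes $\psi_i$ are the cotangent classes of the coarse curve, which we do not stabilize. A \emph{bridge} is a smooth rational component with exactly two nodes or markings.

\begin{definition}\label{def:S}
A \emph{stable section} of type $(g,n)$ and degree $d\in\frac1\ell\Z$ consists of an $n$-pointed twisted curve $C$ of genus $g$, line bundles $L$ and $M$ with $\deg M=d$, an isomorphism $\iota\colon L^{\otimes r}\to\omega_{\log}^{\otimes q}\otimes M^{\otimes\ell}$, and sections $\sigma\in H^0(L)$ and $\rho\in H^0(M)$, such that:
\begin{enumerate}
\item the stabilizers of $C$ act faithfully on $L\oplus M$;
\item $\sigma$ and $\rho$ have finitely many common zeros, none of them a node or a marking;
\item $\omega_{\log}\otimes M^{\otimes\varepsilon}$ is ample for all small $\varepsilon>0$.
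\end{enumerate}
We denote the stack of stable sections by $\mc S_{g,n,d}$.
\end{definition}

The last condition excludes rational tails and requires $\deg M>0$ on bridges. In particular $\omega_{\log}$ is pulled back from the stable model. If $q=0$, or if $(g,n)=(0,2)$, stable sections are the stable quasimaps of \cite{CCK15} to the projective line with orbifold points of orders $r$ and $\ell$. On each component one of $L$ and $M$ has a non-zero section, so $d$ is bounded below for fixed $(g,n)$.

\begin{proposition}\label{prop:proper}
For $2g-2+n>0$, the stack $\mc S_{g,n,d}$ is a proper Deligne--Mumford stack. It has the perfect obstruction theory $(R\pi_*(L\oplus M))^\vee$ relative to the stack of tuples $(C,L,M,\iota)$, which is smooth of dimension $4g-4+n$.
\end{proposition}

\begin{proof}
Let the torus $\{g_1^rg_4=g_2^\ell g_3\}\subset(\C^*)^4$ act on $\C^4$, with coordinates $(\sigma,\rho,\sigma_+,\sigma_-)$, and linearize by the character $g_1g_2g_3^2g_4^2$. The semi-invariant monomials have exponents $m(1,1,2,2)+j(r,-\ell,-1,1)$. Hence the affine quotient is a point, and the semistable locus is $\{(\sigma,\rho)\ne0,\ \sigma_+\sigma_-\ne0\}$. Stabilizers are finite on this locus. By \cite[Theorem~2.7]{CCK15}, the $(0+)$-stable quasimaps of a fixed class to this quotient form a proper Deligne--Mumford stack $\mc Q$.

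Let $\Mbar_{g,n|m}$ be Hassett's space of curves with $n$ ordinary markings and $m$ markings of infinitesimal weight \cite{Has03}; we call the latter \emph{light points}. Recording the divisors of $\sigma_\pm$ and stabilizing gives a proper morphism from $\mc Q$ to $\mc H=[\Mbar_{g,n|m_++m_-}/S_{m_+}\times S_{m_-}]$.

On a sufficiently small \'etale chart $Z\to\Mbar_{g,n}$, choose an isomorphism $\omega_{\log}^{\otimes q}\cong\mc O(D_+-D_-)$, where $D_\pm$ are relative effective divisors avoiding nodes and markings. They define a map $Z\to\mc H$. A point of $\mc Q\times_{\mc H}Z$ is a semistable model of a curve in $Z$, with $L^{\otimes r}\cong M^{\otimes\ell}(D_+-D_-)$ and sections $\sigma,\rho$. On a bridge the linearization has degree $(1+\ell/r)\deg M$, so the two stability conditions agree. Thus $\mc S_{g,n,d}\times_{\Mbar_{g,n}}Z=\mc Q\times_{\mc H}Z$, which proves the first claim.

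The stack of tuples $(C,L,M,\iota)$ is \'etale over the Picard stack of twisted curves. The stack $\mc S_{g,n,d}$ is open in the cone of sections of $L\oplus M$ over it, and this cone has the stated obstruction theory.
\end{proof}

\subsection{Descendant integrals}
The torus $T=\C^*$ acts by rescaling $\iota$. The universal bundles $L$ and $M$ are equivariant, with $\sigma$ and $\rho$ invariant. We choose the equivariant parameter $t$ so that
\[
r\,c_1(L)=q\,c_1(\omega_{\log})+\ell\,c_1(M)+t .
\]
Fix a marking $p$. For $0<a<r$, let $\phi_a$ be $1$ on the components of $\mc S_{g,n,d}$ where $L$ has age $a/r$ at $p$, and $0$ elsewhere. Let $\phi_r$ be $c_1(L|_p)$ on the components where $p$ is untwisted, and $0$ elsewhere. In both cases, $\phi_a$ imposes that $\sigma^r$ vanish to order at least $a$ at $p$ on the coarse curve. Define $\phi'_1,\dots,\phi'_\ell$ in the same way from $M$.

For $q=s-r$ and $m_i=rk_i+a_i$ with $a_i\in[r]$, define the non-equivariant numbers
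\begin{equation}\label{eq:F}
F^{r,s}_g[m_1,\dots,m_n]=\prod_{i=1}^n\frac{m_i!^{(r)}}{r^{k_i}}\int_{[\mc S_{g,n,0}]^{\vir}}\prod_{i=1}^n\phi_{a_i}\psi_i^{k_i}.
\end{equation}
By Riemann--Roch, they vanish unless
\begin{equation}\label{eq:dim}
m_1+\dots+m_n=s(2g-2+n).
\end{equation}

\begin{proposition}\label{prop:theta}
Let $1\le s\le r-1$. Then $\mc S_{g,n,0}$ is the moduli space of $r$-th roots of $\omega_{\log}^{\otimes(s-r)}$ on stable twisted curves. Its virtual class is $c_{\mathrm{top}}(R^1\pi_*L)$, and $\phi_r=0$ at $t=0$. For $a_i\in[r-1]$,
\[
F^{r,s}_g[m_1,\dots,m_n]=\Bigl(\frac{s-r}{r}\Bigr)^{2g-2+n}\prod_{i=1}^nm_i!^{(r)}\int_{\Mbar_{g,n}}\Theta^{r,s}_{g,n}(a)\prod_{i=1}^n\psi_i^{k_i}.
\]
\end{proposition}

\begin{proof}
On a component where $\rho\not\equiv0$ we have $\deg M\ge0$. On a component where $\rho\equiv0$ we have $\deg L\ge0$. Since $q<0$, it follows that $\ell\deg M=r\deg L-q\deg\omega_{\log}\ge0$, and stability excludes equality. So $d=0$ forces $\rho$ to trivialize $M$ and $C$ to be stable. Then $L$ has negative degree on every component, and $\sigma=0$. This identifies the stack. The pair $(M,\rho)$ is rigid and unobstructed, so the obstruction bundle is $R^1\pi_*L$. At an untwisted marking $L|_p$ is torsion, which gives $\phi_r=0$.

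By definition \cite{BCGS25}, $\Theta^{r,s}_{g,n}(a)$ is $(s-r)^{2-2g-n}\,r^{((2g-2+n)(r-s)+\sum a_i)/r}$ times the push-forward of this top Chern class. By \eqref{eq:dim}, the exponent of $r$ equals $2g-2+n-\sum k_i$.
\end{proof}

The factor $(s-r)^{2g-2+n}$ accounts for the normalization $y=z^{s-r}$ used in \cite{BCGS25}.

\subsection{Fixed loci and the two-point function}
We use virtual localization \cite{GP99}, in the general form of \cite{AKLPR22}. Fix $t\in\C^*$, put $\lambda=t/r$ and $\lambda'=-t/\ell$, and weight degree $d$ by $Q^d$. Identities are understood order by order in $Q^{1/\ell}$.

Let $H=H_0\oplus H_\infty$ have basis $\phi_1,\dots,\phi_r;\ \phi'_1,\dots,\phi'_\ell$. Put $\phi_0=\phi_r/\lambda$ and $\phi_0'=\phi'_\ell/\lambda'$. The symmetric bivector
\[
\eta^{-1}=r\sum_{a=1}^r\phi_a\otimes\phi_{r-a}+\ell\sum_{a=1}^\ell\phi'_a\otimes\phi'_{\ell-a}
\]
is the inverse of a pairing on $H$. We write this pairing as a dot and use it to identify $H$ with its dual.

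\subsubsection{Fixed loci}\label{sec:fixed}
Consider a $T$-fixed stable section. If neither $\sigma$ nor $\rho$ vanishes identically on a component, then the rescaling of $\sigma^r/\rho^\ell$ must be undone by automorphisms of that component. The component is therefore a bridge on which $\sigma^r/\rho^\ell$ is a non-constant monomial, and we call it \emph{moving}. The other components form maximal connected subcurves on which $\sigma\equiv0$ or $\rho\equiv0$. We call these $0$-\emph{vertices} and $\infty$-\emph{vertices}.

Vertices are joined to each other and to markings by chains of moving bridges. Such a chain lies over a node or a marking of the stable model, where $\omega_{\log}$ is trivialized by the residue. Its contribution is thus the same as in $\mc S_{0,2,d}$. We shall not need its value, only that the $\psi$-classes at its two ends are non-zero multiples of $t$.

Cutting a fixed curve at a node between a vertex and a chain produces the usual factor
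\begin{equation}\label{eq:node}
\frac{\eta^{-1}}{-\psi-\psi'} ,
\end{equation}
see \cite{AGV08,Liu13}. Indeed, suppose that $\sigma$ vanishes at the node and that its stabilizer has order $e$. There are $r/e$ gluings, the smoothing parameter has class $(-\psi-\psi')/e$, and the normalization sequence contributes $\lambda$ if $e=1$.

On a $0$-vertex of type $(g,n)$, the section $\rho$ identifies $M$ with $\mc O(D)$, where $D$ is a divisor of $m$ light points. The bundle $L$ is then an $r$-th root of $\omega_{\log}^{\otimes q}(\ell D)$. For given ages, these data form a smooth stack, which is either empty or of degree $r^{2g-1}$ over $[\Mbar_{g,n|m}/S_m]$. Its dimension is the virtual dimension of the fixed part of the obstruction theory. The moving part is $R\pi_*L$, with weight $\lambda$.

The description of $\infty$-vertices is obtained by exchanging
\begin{equation}\label{eq:sym}
(L,M,r,\ell,q,t)\longleftrightarrow(M,L,\ell,r,-q,-t).
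\end{equation}
The weight of a $0$-vertex is $Q^m$, and that of an $\infty$-vertex is $(Q^{r/\ell})^m\,Q^{-q(2g-2+n)/\ell}$.

\subsubsection{The two-point function}
Define $V(u,v)\in H\otimes H$ by
\[
\phi\cdot V(u,v)\cdot\tilde\phi=\frac{\phi\cdot\tilde\phi}{u+v}+\sum_{d>0}Q^d\int_{[\mc S_{0,2,d}]^{\vir}}\frac{\phi}{u-\psi_1}\,\frac{\tilde\phi}{v-\psi_2}.
\]
By localization, each integral is a rational function that vanishes at $u=\infty$. Its denominator is a polynomial in $u$ times a polynomial in $v$.

For $j\in\Z$, define $I_j(u)\in H$ as follows. For $0\le a\le r$,
\begin{equation}\label{eq:I}
I_j(u)\cdot\phi_a=\frac1r\sum_{\substack{m\ge0\\ \beta=(\ell m-j)/r\,\in\,a/r+\Z}}\frac{Q^m}{m!\,u^m}\,\frac{\prod_{b<a/r}(\lambda+bu)}{\prod_{b\le\beta}(\lambda+bu)},
\end{equation}
where $b$ runs over $a/r+\Z$. The pairing $I_j(u)\cdot\phi'_a$ is given by the same formula, with $(r,\ell,\lambda,j)$ replaced by $(\ell,r,\lambda',-j)$ and $Q^m$ replaced by $Q^\beta$. The next lemma is the standard graph space argument of Givental, in the quasimap form of \cite{CCK15}.

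\begin{lemma}\label{lem:V}
For $-\ell\le j\le r$ we have $I_j(u)\cdot V(-u,v)=I_j(v)/(v-u)$.
\end{lemma}

\begin{proof}
Consider twisted curves consisting of a parametrized $\P^1$ with a chain of bridges attached at $\infty$, and one marking at the end of the chain. If the chain is empty, the marking is $\infty$. Let $\mc G_d$ parametrize such curves together with data $(L,M,\iota,\sigma,\rho)$ as in Definition~\ref{def:S}. Now $\iota$ is an isomorphism $L^{\otimes r}\cong M^{\otimes\ell}(-j[0])$, and stability means $\deg M>0$ on the components of the chain.

This stack is a closed substack of the graph space of \cite[Section~2.5.3]{CCK15} for the quotient used in Proposition~\ref{prop:proper}. It is cut out by prescribing the images in $\P^1$ of the marking and of the divisors of $\sigma_\pm$. Hence it is proper, and it has a virtual class as before. Let a second torus rotate $\P^1$ with tangent weight $u$ at $0$. All equivariant integrals of $\phi\psi^k$ over $\mc G_d$ are then polynomial in $u$.

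At a fixed point, $\sigma$ or $\rho$ vanishes on the parametrized component. If $\sigma$ does, then $M=\mc O(m[0])$ and $\deg L=\beta$ there. The weights of $L$ at $0$ and $\infty$ are $\lambda+\beta u$ and $\lambda$. Deformations of the divisor $m[0]$ contribute $1/(m!u^m)$, the complex $R\Gamma(L)$ contributes the ratio of products in \eqref{eq:I} with $0\le a<r$, and the automorphisms of $L$ contribute $1/r$. The case $\rho\equiv0$ is symmetric. The cotangent weight at $\infty$ is $u$, so \eqref{eq:node} gives
\[
\sum_dQ^d\int_{[\mc G_d]^{\vir}}\frac{\phi}{v-\psi}=I_j(u)\cdot V(-u,v)\cdot\phi .
\]

Each coefficient in $Q$ of $(v-u)I_j(u)\cdot V(-u,v)$ has as denominator a polynomial in $u$ times a polynomial in $v$. We have just seen that its expansion at $v=\infty$ has coefficients polynomial in $u$. It is therefore a polynomial in $u$. For $-\ell\le j\le r$ we always have $\beta\ge-1$, so $I_j(u)$ is bounded as $u\to\infty$. The polynomial is then bounded, hence constant in $u$. Its value at $u=v$ is $I_j(v)$.
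\end{proof}

\section{The $(r,s)$ spectral curves}

In this section we match the localization formula on $\mc S_{g,n,d}$ with Eynard's formula for the curve
\begin{equation}\label{eq:curve}
\Sigma=\P^1,\qquad x=z^r+Qz^{-\ell}-t\log z,\qquad dy=z^{q-1}dz,\qquad B=\frac{dz_1dz_2}{(z_1-z_2)^2}.
\end{equation}
Theorem~\ref{thm:A} follows by letting $Q$ and $t$ tend to zero. Until then, $t\ne0$ is fixed, $Q\ne0$ is small, and the key points are the $r+\ell$ simple zeros $p_\alpha$ of $dx$.

\subsection{Gaussian integrals}
As $Q\to0$, exactly $r$ of the $p_\alpha$ tend to the roots $z_\alpha$ of $z^r=\lambda$. These roots are the critical points of $x^0=z^r-t\log z$. Put $\mu_\alpha=x(p_\alpha)-x^0(z_\alpha)=O(Q)$. Fix $\sqrt\lambda$, and choose the sign of $\zeta_\alpha$ so that $d\zeta_\alpha=r\sqrt\lambda\,dz/z$ at $z_\alpha$ when $Q=0$. Define a basis $e_\alpha$ of $H_0$ by
\begin{equation}\label{eq:frame}
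\phi_a=\frac1{r\sqrt\lambda}\sum_\alpha z_\alpha^a\,e_\alpha,\qquad0\le a\le r .
\end{equation}
It is orthonormal, since $r\sum_{a=1}^r\phi_a\otimes\phi_{r-a}=\sum_\alpha e_\alpha\otimes e_\alpha$. Finally, put
\[
\gamma_b(u)=\exp\Bigl(-\sum_{d\ge1}\frac{\ms B_{d+1}(b)}{d(d+1)}\Bigl(-\frac u\lambda\Bigr)^d\Bigr),\qquad\Delta(u)\phi_a=\gamma_{a/r}(u)\,\phi_a .
\]
These series satisfy $\gamma_{b+1}(u)=(1+bu/\lambda)\gamma_b(u)$ and $\gamma_b(u)\gamma_{1-b}(-u)=1$.

The substitution $z\mapsto Q^{1/\ell}/z$ replaces $(r,\ell,t,Q)$ by $(\ell,r,-t,Q^{r/\ell})$ in $dx$. It sends $z^{j}dz/z$ to $-Q^{j/\ell}z^{-j}dz/z$. We use it to make the same definitions for the other $\ell$ critical points and for $H_\infty$, reversing $\zeta_\alpha$ to absorb the sign. This substitution matches the symmetry \eqref{eq:sym}. The factor $Q^{j/\ell}$ matches the powers of $Q$ in $I_j$ and, for $j=q$, in the weight of an $\infty$-vertex. It will therefore suffice to compute on $H_0$.

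Let $\mu$ be the operator with $\mu e_\alpha=\mu_\alpha e_\alpha$, and set
\[
U(u)=e^{\mu/u}\Delta(u),\qquad R_j(u)=\sum_\alpha R_{j,\alpha}(u)\,e_\alpha,\qquad R_{j,\alpha}=\ms G_\alpha[z^{j-1}dz].
\]
Note that $U(-u)\phi\cdot U(u)\tilde\phi=\phi\cdot\tilde\phi$. The vectors $R_j(0)$ with $-\ell<j\le r$ form a basis of $H$, by the Vandermonde determinant.

\begin{lemma}\label{lem:R}
For all $j\in\Z$ we have $R_j(u)=U(u)I_j(-u)$.
\end{lemma}

\begin{proof}
For $x^0$, the substitution $z^r=uZ$ turns the Gaussian integral of $z^{j-1}dz$ into the integral defining $\Gamma(\lambda/u+j/r)$. By Stirling's series, the analogue of $R_j$ for $x^0$ is
\[
R^0_j(u)=\frac{\gamma_{j/r}(u)}{r\sqrt\lambda}\sum_\alpha z_\alpha^je_\alpha .
\]
Expanding $e^{-Qz^{-\ell}/u}$ under the integral gives, on $H_0$,
\begin{equation}\label{eq:expand}
e^{-\mu/u}R_j(u)=\sum_{m\ge0}\frac{(-Q/u)^m}{m!}R^0_{j-\ell m}(u).
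\end{equation}
We have $R^0_{r-a}(u)=\Delta(u)\phi_{r-a}$ for $0\le a\le r$, and $R^0_{j+r}(u)=(\lambda+ju/r)R^0_j(u)$. Hence, for $\beta\in a/r+\Z$,
\[
R^0_{-r\beta}(u)=\frac{\prod_{b<a/r}(\lambda-bu)}{\prod_{b\le\beta}(\lambda-bu)}\,\Delta(u)\phi_{r-a}.
\]
The basis dual to $(\phi_a)_{a\in[r]}$ is $(r\phi_{r-a})_{a\in[r]}$. So the right-hand side of \eqref{eq:expand} is the $H_0$-component of $\Delta(u)I_j(-u)$.
\end{proof}

Write $W=\sum_\alpha W_\alpha e_\alpha$ and $E=\sum E_{\alpha\alpha'}\,e_\alpha\otimes e_{\alpha'}$ for the leg and edge factors in Eynard's formula for \eqref{eq:curve}.

\begin{lemma}\label{lem:WE}
For $-\ell\le j\le r$, put $f_j=z^{j-1}dz/dx$. Then
\[
R_j(-u)\cdot W(u;z)=-\sum_{k\ge0}u^k\,d\Bigl(-\frac d{dx}\Bigr)^kf_j(z),\qquad R_j(-u)\cdot E(u,v)=\frac{R_j(-u)-R_j(v)}{u+v}.
\]
\end{lemma}

\begin{proof}
The rational functions $(-d/dx)^kf_j$ have poles only at the $p_\alpha$. Write $R_{j,\alpha}=\sum_mR^{(m)}u^m$ and $\zeta=\zeta_\alpha$. The even part of $f_j$ at $p_\alpha$ is a holomorphic function of $x$, and the odd part is $\sum_mR^{(m)}\zeta^{2m-1}/(2m-1)!!$. Moreover,
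\[
\Bigl(-\frac d{dx}\Bigr)^k\frac{\zeta^{2m-1}}{(2m-1)!!}=
\begin{cases}(-1)^m(2k-2m-1)!!\,\zeta^{2m-2k-1}&k\ge m,\\ (-1)^k\zeta^{2m-2k-1}/(2m-2k-1)!!&k<m.\end{cases}
\]
By the first case, both sides of the first identity have principal part $R_{j,\alpha}(-u)\epsilon_\alpha(u;z)$ at $p_\alpha$. They are therefore equal on $\P^1$. Now insert this identity in the definition of $E$. By the second case, the residue at $p_\alpha$ is $-\sum_{k<m}R^{(m)}(-u)^kv^{m-k-1}$, which is the second identity.
\end{proof}

\subsection{The localization graph sum}
Fix $a_1,\dots,a_n\in[r]$, with $n\ge1$ and $2g-2+n>0$, and put
\[
\Omega=\sum_dQ^d\int_{[\mc S_{g,n,d}]^{\vir}}\prod_{i=1}^n\frac{\phi_{a_i}}{w_i-\psi_i},
\]
expanded in the $w_i^{-1}$. We bring $\Omega$ to the form of Theorem~\ref{thm:Eyn} in three steps, following the pattern of \cite{Giv01}.

\subsubsection{Vertices}
Consider a $0$-vertex of type $(g,n)$ with ages $a_i/r$, and put $K=c_1(\omega_{\log})$. Chiodo's formula \cite{Chi08}, in its version for roots of an arbitrary line bundle \cite[Section~2]{JPPZ20}, gives the non-equivariant Chern characters
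\[
(d+1)!\,\mathrm{ch}_d(R\pi_*L)=\pi_*\Bigl(K^{d+1}\ms B_{d+1}\Bigl(\frac{qK+\ell D}{rK}\Bigr)\Bigr)-\sum_i\ms B_{d+1}\Bigl(\frac{a_i}r\Bigr)\psi_i^d+\frac r2\sum_{a=0}^{r-1}\ms B_{d+1}\Bigl(\frac ar\Bigr)\,j_{a*}\frac{\psi^d-(-\psi')^d}{\psi+\psi'} .
\]
Here $j_a$ is Chiodo's boundary map for a node with a chosen branch of age $a/r$. The terms at markings and nodes are the usual ones, because $D$ avoids these points.

The inverse equivariant Euler class of $R\pi_*L$ is $\lambda^{-\chi(L)}\exp\bigl(\sum_{d\ge1}(-\lambda)^{-d}(d-1)!\,\mathrm{ch}_d\bigr)$. We exponentiate and push forward to $\Mbar_{g,n|m}$ as in \cite[Corollary~4]{JPPZ17}. The result is a sum over dual graphs, with $\Delta(\psi)$ on each leg and
\[
\frac{\eta^{-1}-\Delta(\psi)\otimes\Delta(\psi')\,\eta^{-1}}{\psi+\psi'}
\]
on each edge. A vertex of such a graph carries the class $e^{\pi_*h(D,K)}$, where
\begin{equation}\label{eq:h}
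h(D,K)=\sum_{d\ge1}\frac{(-\lambda)^{-d}}{d(d+1)}K^{d+1}\ms B_{d+1}\Bigl(\frac{qK+\ell D}{rK}\Bigr).
\end{equation}
It also carries the number $r^{2g-1}\lambda^{-\chi(L)}$ computed from its own genus, ages and light points, or $0$ if no root exists. By Riemann--Roch, this number equals
\[
\sum_\alpha\bigl(r\sqrt\lambda\,z_\alpha^{-q}\bigr)^{2g-2+n}z_\alpha^{-\ell m}\prod_{i=1}^n\frac{z_\alpha^{a_i}}{r\sqrt\lambda}.
\]
In view of \eqref{eq:frame}, it is diagonal in the basis $e_\alpha$.

We combine this with Section~\ref{sec:fixed}. Put $\delta(u,v)=\eta^{-1}/(u+v)$. Let $V^{\mathrm{mov}}(u,v)$ be $\delta(u,v)$ plus the contribution to $V(u,v)$ of the fixed curves without vertices. Then $\Omega$ is a sum over coloured connected graphs, weighted by $|\Aut|^{-1}$, whose vertices are stable or of type $(0,2)$. A vertex of colour $\alpha$ in $H_0$ carries
\begin{equation}\label{eq:vertex}
\bigl(r\sqrt\lambda\,z_\alpha^{-q}\bigr)^{2g-2+n}\sum_m\frac{(Qz_\alpha^{-\ell})^m}{m!}\,e^{\pi_*h(D,K)}\qquad\text{on }\bigsqcup_m\Mbar_{g,n|m},
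\end{equation}
with $m\ge1$ for type $(0,2)$. The edges and legs carry the power series
\begin{equation}\label{eq:bare}
\ms P(u,v)=\delta(u,v)+\Delta(u)\otimes\Delta(v)\,V^{\mathrm{mov}}(-u,-v),\qquad \ms L_i(u)=\Delta(u)V^{\mathrm{mov}}(-u,w_i)\cdot\phi_{a_i},
\end{equation}
where $u$ and $v$ stand for the $\psi$-classes of the half-edges. The factor $\ms P$ collects both the moving chains and the edges of Chiodo's formula. The same expansion applies to $V-V^{\mathrm{mov}}$.

\subsubsection{Light points}
The next lemma is a version of the cluster expansion used for stable quotients in \cite{MOP11,PP13}.

\begin{lemma}\label{lem:light}
Let $h(D,K)$ be any power series without terms of degree less than $2$. There are $\nu,c_0,c_1,\ldots\in\C[[Q]]$ such that
\begin{equation}\label{eq:light}
\sum_{m\ge0}\frac{(-Q/u)^m}{m!}e^{-h(-mu,u)/u}=\exp\Bigl(-\frac\nu u-\sum_{d\ge0}c_du^d\Bigr).
\end{equation}
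Consider the class $\sum_m\frac{Q^m}{m!}e^{\pi_*h}\prod_{i=1}^n(u_i-\psi_i)^{-1}$ on $\bigsqcup_m\Mbar_{g,n|m}$. If $2g-2+n>0$, its push-forward to $\Mbar_{g,n}$ is
\[
\exp\Bigl(\sum_{d\ge0}c_d\kappa_d\Bigr)\prod_{i=1}^n\frac{e^{\nu/u_i}}{u_i-\psi_i}.
\]
If $(g,n)=(0,2)$, its integral is $(e^{\nu/u_1+\nu/u_2}-1)/(u_1+u_2)$.
\end{lemma}

\begin{proof}
Let $K_j$ be the restriction of $K$ to the $j$-th light point, and let $D_{jj'}$ be the divisor where two light points meet. Write $h=h(0,K)+Dh_1(D,K)$. Then
\[
e^{\pi_*h}=e^{\pi_*h(0,K)}\prod_{j=1}^m\exp h_1\Bigl(-K_j+\sum_{j'\ne j}D_{jj'},\,K_j\Bigr).
\]
Expand the product into monomials. The pairs $jj'$ occurring in a monomial form a graph on $[m]$, and we sort the monomials by its connected components. On the locus $D_S$ where the points of $S\subset[m]$ coincide, the $K_j$ with $j\in S$ have a common value $K_S$. Each $D_{jj'}$ with $j,j'\in S$ restricts there to $-K_S$. Hence the product equals the sum, over partitions of $[m]$, of $\prod_S[D_S]\,\varphi_{|S|}(K_S)$, for power series $\varphi_b$ depending only on $h$.

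The relations used remain true under the substitution $K_j\mapsto u$, $D_{jj'}\mapsto-u$, $[D_S]\mapsto(-u)^{|S|-1}$. Put $\varphi=\sum_{b\ge1}Q^b\varphi_b/b!$. By the exponential formula, the left-hand side of \eqref{eq:light} is $\exp(-(h(0,u)+\varphi(u))/u)$. This proves \eqref{eq:light}, with $h(0,u)+\varphi(u)=\nu+\sum_dc_du^{d+1}$.

For a partition with $N$ blocks, the locus $\bigcap_SD_S$ is $\Mbar_{g,n|N}$. So we may replace our class by
\[
\sum_N\frac1{N!}\,e^{\pi_*h(0,K)}\prod_{j=1}^N\varphi(K_j)\prod_{i=1}^n\frac1{u_i-\psi_i}\qquad\text{on }\bigsqcup_N\Mbar_{g,n|N}.
\]
The map forgetting the last light point is the universal curve. The other $K_j$ and the classes $\pi_*K^{d+1}$ are pulled back along it. The class $\psi_i$ differs from its pull-back by the $i$-th section, on which $K$ vanishes. Forgetting a point therefore produces the factor $\pi_*\varphi(K)+\nu\sum_iu_i^{-1}$, and summing over $N$ gives the stable case. For $(g,n)=(0,2)$ we have $K=0$, and the process stops at the point $\Mbar_{0,2|1}$. This gives $\sum_{N\ge1}\frac{\nu^N}{N!}(u_1^{-1}+u_2^{-1})^{N-1}(u_1u_2)^{-1}$, as claimed.
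\end{proof}

Apply the lemma to \eqref{eq:vertex}. For the series \eqref{eq:h} we have $e^{-h(-mu,u)/u}=\gamma_{(q-\ell m)/r}(u)$. By \eqref{eq:expand}, the series \eqref{eq:light}, with $Qz_\alpha^{-\ell}$ in place of $Q$, equals $r\sqrt\lambda\,z_\alpha^{-q}e^{-\mu_\alpha/u}R_{q,\alpha}(u)$. Hence $\nu=\mu_\alpha$. Since $R_{q,\alpha}=\ms G_\alpha[dy]$ and $\kappa_0=2g-2+n$, we obtain two rules.
\begin{itemize}
\item A stable vertex becomes the vertex factor of Theorem~\ref{thm:Eyn}. Each series $f(u)$ inserted at it is replaced by $[e^{\mu/u}f(u)]_+$.
\item A vertex of type $(0,2)$, summed over colours, contracts two series $f,\tilde f\in H[[u]]$ into
\[
f\circ\tilde f=\Res_{u=0}\Res_{v=0}\ f(u)\cdot\frac{e^{\mu/u+\mu/v}-1}{u+v}\,\tilde f(v)\,du\,dv .
\]
\end{itemize}

\subsubsection{Chains}
Summing over the chains of $(0,2)$-vertices replaces $\ms P$ and $\ms L_i$ by
\[
\ms P_*=\ms P+\ms P\circ\ms P+\ms P\circ\ms P\circ\ms P+\cdots,\qquad\ms L_{i*}=\ms L_i+\ms P_*\circ\ms L_i .
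\]
These sums converge $Q$-adically, because $\mu$ vanishes at $Q=0$. Thus $\Omega$ is a sum over stable graphs with the vertex factors of Theorem~\ref{thm:Eyn}, and with edge and leg factors
\[
\bar{\ms P}=[e^{\mu/u}\otimes e^{\mu/v}\,\ms P_*]_+,\qquad\bar{\ms L}_i=[e^{\mu/u}\ms L_{i*}]_+ .
\]

\begin{lemma}\label{lem:chains}
We have
\[
\bar{\ms P}(u,v)=\delta(u,v)+U(u)\otimes U(v)\,V(-u,-v),\qquad\bar{\ms L}_i(u)=U(u)V(-u,w_i)\cdot\phi_{a_i}.
\]
\end{lemma}

\begin{proof}
When an argument of $\delta$ is contracted by $\circ$, we expand $\delta$ in non-negative powers of that argument. Evaluating the residues gives
\begin{equation}\label{eq:delta}
f-\delta\circ f=e^{-\mu/u}[e^{\mu/u}f]_+,\qquad\delta-\delta\circ\delta=e^{-\mu/u}\otimes e^{-\mu/v}\,\delta .
\end{equation}
Put $\ms A=\ms P-\delta$. By \eqref{eq:bare}, the graph expansion of $V$ itself reads
\begin{align*}
\Delta(u)V(-u,w_i)\cdot\phi_{a_i}&=\ms L_i+\ms A\circ\ms L_{i*}=\ms L_{i*}-\delta\circ\ms L_{i*},\\
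\Delta(u)\otimes\Delta(v)\,V(-u,-v)&=\ms A+\ms A\circ\ms A+\ms A\circ\ms P_*\circ\ms A\\
&=(\ms P_*-\delta\circ\ms P_*-\ms P_*\circ\delta+\delta\circ\ms P_*\circ\delta)-(\delta-\delta\circ\delta).
\end{align*}
Multiply these identities by $e^{\mu/u}$ and by $e^{\mu/u}\otimes e^{\mu/v}$ respectively, and apply \eqref{eq:delta} in each variable.
\end{proof}

\subsection{Comparison with topological recursion}
For $a\in[r]$, define a formal Laplace transform by
\[
\mc L_a(z^{j-1}dz)=I_j(w)\cdot\phi_a\in\C[t,Q]((w^{-1})),\qquad j\in\Z .
\]
The coefficients are polynomial in $t$ because all denominators $\lambda+bw$ in \eqref{eq:I} have $b>0$. The $m$-th term of \eqref{eq:I} has degree at most $-m-(\ell m-j)/r$ in $w$. Hence $\mc L_a$ extends to Laurent expansions of forms at $z=\infty$, and each coefficient of $\mc L_a(\theta)$ is a finite $\C[t,Q]$-linear combination of coefficients of $\theta$.

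\begin{proposition}\label{prop:mirror}
Let $\omega^{t,Q}_{g,n}$ be the correlators of \eqref{eq:curve}. As Laurent series in $Q^{1/\ell}$,
\[
\Omega=(\mc L_{a_1}\otimes\dots\otimes\mc L_{a_n})\,\omega^{t,Q}_{g,n},
\]
where the $i$-th transform uses the variable $w_i$.
\end{proposition}

\begin{proof}
Both sides are sums over stable graphs with the same vertex factors. By Lemmas~\ref{lem:V}, \ref{lem:R} and \ref{lem:chains}, for $-\ell\le j\le r$ we have
\[
R_j(-u)\cdot\bar{\ms P}(u,v)=\frac{R_j(-u)-R_j(v)}{u+v},\qquad R_j(-u)\cdot\bar{\ms L}_i(u)=\frac{I_j(w_i)\cdot\phi_{a_i}}{w_i-u}.
\]
The $R_j(0)$ span $H$, so the first identity and Lemma~\ref{lem:WE} give $\bar{\ms P}=E$.

For the legs, Lemma~\ref{lem:R} turns $\ms G_\alpha[f\,dx]=u\,\ms G_\alpha[df]$ into $\mc L_a(-df)=w^{-1}\mc L_a(f\,dx)$. This holds for $f=z^j$, hence for all Laurent series in $z^{-1}$. Applying it $k+1$ times,
\[
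\mc L_a\Bigl(-d\Bigl(-\frac d{dx}\Bigr)^kf_j\Bigr)=w^{-k-1}\mc L_a(f_j\,dx)=w^{-k-1}I_j(w)\cdot\phi_a .
\]
By Lemma~\ref{lem:WE}, the vectors $\mc L_{a_i}W(u;\cdot)$ and $\bar{\ms L}_i(u)$ have the same pairing with each $R_j(-u)$. They are therefore equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $q=s-r$. For $(t,Q)$ near $(0,0)$, consider generalized topological recursion on \eqref{eq:curve}, with all special points of the unit disc as key points. At $(t,Q)=(0,0)$ this is \eqref{eq:rs}. For $Q\ne0$ the origin has type $(-\ell,q)$, and it is not special because $\ell\ge q$. By (T2), for $t\ne0$ and small $Q\ne0$ the correlators are those of Proposition~\ref{prop:mirror}.

By (T3), their expansion coefficients at $z_i=\infty$ are holomorphic at $Q=0$. So the coefficient of $Q^0$ in Proposition~\ref{prop:mirror} reads
\[
\int_{[\mc S_{g,n,0}]^{\vir}}\prod_{i=1}^n\frac{\phi_{a_i}}{w_i-\psi_i}=(\mc L_{a_1}\otimes\dots\otimes\mc L_{a_n})\,\omega^{t,Q}_{g,n}\Big|_{Q=0}.
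\]
The left-hand side is polynomial in $t$, by properness. The right-hand side is holomorphic at $t=0$, by (T3) again. We may therefore set $t=0$.

By \eqref{eq:rec} and symmetry, the correlator of \eqref{eq:rs} is a linear combination of products of the forms $d\xi_{k,a}$ with $k\ge0$ and $a\in[r]$. At $t=Q=0$, formula \eqref{eq:I} shows that $\mc L_{a}(r^{-k}d\xi_{k,a'})$ equals $w^{-k-1}$ if $a=a'$ and vanishes otherwise. This proves \eqref{eq:A}.
\end{proof}

In particular, $F_g^{r,s}[m_1,\dots,m_n]$ is the coefficient of $\prod_iz_i^{-m_i-1}dz_i$ in $\omega_{g,n}$. It does not depend on $\ell\ge\max(1,s-r)$, and we take $\ell$ in this range from now on.

\begin{example}
Let $(r,s)=(2,3)$, $\ell=1$ and $(g,n)=(1,1)$. Two fixed loci contribute to the integral of $\phi_1\psi_1$. The locus $\sigma\equiv0$ has degree $2$ over $\Mbar_{1,1}$ and contributes $2/24$. On the other locus, $\rho$ vanishes on the genus one component, where $M=\omega_{\log}^{-1}$, and the marking lies on a moving bridge. It contributes $-t\int_{\Mbar_{1,1}}(t+2\psi)/(t+\psi)=-1/24$. The total is $1/24$, in agreement with $\omega_{1,1}=dz/(16z^4)$.
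\end{example}

\subsection{Integrability}
Define the descendant potential
\[
Z^{r,s}=\exp\Biggl(\sum_{\substack{g\ge0,\ n\ge1\\2g-2+n>0}}\frac{\hbar^{2g-2+n}}{n!}\sum_{m_1,\dots,m_n\ge1}F^{r,s}_g[m_1,\dots,m_n]\,x_{m_1}\cdots x_{m_n}\Biggr).
\]
Recall that a KP tau function $Z$ solves the $r$-KdV hierarchy if the derivatives $\partial\log Z/\partial x_{rk}$ are independent of the times for all $k\ge1$.

\begin{corollary}\label{cor:KP}
For all $r,s\ge1$, the potential $Z^{r,s}$ is a KP tau function. It is an $r$-KdV tau function if and only if $s\le r+1$. For $r\ge2$ and $s=r+1$ it is, up to rescaling of the variables, the potential of Witten's $r$-spin class.
\end{corollary}

\begin{proof}
Generalized topological recursion on a rational curve is KP integrable \cite[Theorem~6.4]{ABDKS25}. As in \cite{BCGS25}, the first claim therefore follows from Theorem~\ref{thm:A}.

For $s=r+1$ and $r\ge2$, (T2) and (T3) identify the correlators with the limit as $\varepsilon\to0$ of the Eynard--Orantin correlators of $x=z^r-\varepsilon z$, $y=z$. This limit generates the $r$-spin numbers \cite{CCGG24}, which do not involve $a=r$. For $(r,s)=(1,2)$ all correlators vanish, and for $s<r$ we have $\phi_r=0$.

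For $s=r$, both $L$ and $M$ have degree zero on every component. So $\sigma^r/\rho^\ell$ is constant and defines a map $\mc S_{g,n,0}\to\P^1$, along which $L^{\otimes r}$ is pulled back from $\mc O(1)$. The product of $\phi_r$ with any $\phi_a$ at another marking then vanishes: for $a=r$ because $c_1(\mc O(1))^2=0$, and for $a<r$ because the map is constant on the support of $\phi_a$. Hence the $x_{rk}$ enter $\log Z^{r,r}$ only through linear terms.

Finally, for $s\ge r+2$, formula \eqref{eq:03} gives $F_0^{r,s}[r,1,s-r-1]\ne0$.
\end{proof}

\section{Polynomiality and arbitrary spectral curves}

The recursion \eqref{eq:rec} uses $dx$ and $dy$ only near the key points, so we are free to modify them locally. We do so in two ways to prove Theorems~\ref{thm:B} and~\ref{thm:C}.

\subsection{Polynomiality}
Take any spectral curve and choose a coordinate $z$ centred at each key point. For $N\in\Z$, let $\omega^{[N]}_{g,n}$ be the correlators obtained after replacing $(dx,dy)$ by $(z^Ndx,z^{-N}dy)$ near every key point. A point of type $(r,q)$ acquires type $(r+N,q-N)$, so $s=r+q$ is unchanged.

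\begin{lemma}\label{lem:poly}
The correlator $\omega^{[N]}_{g,n}$ is a polynomial in $N\in\Z$. It depends only on the first $J$ Laurent coefficients of $dx$ and $dy$ at the key points, where $J$ depends only on $(g,n)$ and on the values of $s$.
\end{lemma}

\begin{proof}
We use (T1). The modification leaves $XY$ unchanged, and $XY$ has order $s-2$. It replaces $X^{(k)}/X$ by
\[
\sum_{i=0}^k\binom ki N(N-1)\cdots(N-i+1)\,z^{-i}\,\frac{X^{(k-i)}}X .
\]
This is a polynomial in $N$ whose coefficients have poles of order at most $k$. The same holds for $Y^{(k)}/Y$. By induction on $2g-2+n$, the recursion \eqref{eq:rec} produces polynomials in $N$, with pole orders bounded in terms of $(g,n)$ and the values of $s$. The number of Laurent coefficients that enter each residue is then bounded in the same terms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Polynomiality is Lemma~\ref{lem:poly} applied to $dx=dz/z$ and $dy=z^{s-1}dz$, with $N=r$. For $r\ge1$, rescaling $dx$ in Theorem~\ref{thm:A} gives
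\[
\Pi(r)=r^{2g-2+n}F^{r,s}_g[m_1,\dots,m_n].
\]
If $r>s(2g-2+n)$, then $s<r$ and all $m_i<r$, so Proposition~\ref{prop:theta} applies with $k_i=0$.
\end{proof}

\begin{example}
Let $s=3$, $g=0$ and $m=(1,1,1,3)$. For large $r$, Chiodo's formula gives $\int c_1(R^1\pi_*L)=(3-r)/r^2$, so $\Pi(r)=3(3-r)$. At $r=3$ this vanishes, as the proof of Corollary~\ref{cor:KP} requires. At $r=2$ it equals $3=3!!\int_{\Mbar_{0,4}}\psi_4$, the value for the Airy curve.
\end{example}

\subsection{The graph sum}
Suppose that $dx$ is holomorphic at all key points. At a key point $o$ of type $(r,q)$, put $s=r+q$ and choose a coordinate in which
\[
dx=d(z^r),\qquad dy=\sum_{j\ge q}y_jz^{j-1}dz .
\]
The point is tame if and only if $q\ge0$ or $y_0=0$. Define
\begin{equation}\label{eq:Fo}
F^o_g[m_1,\dots,m_n]=\sum_{n'\ge0}\frac{y_q^{2-2g-n-n'}}{n'!}\sum_{\substack{j_1,\dots,j_{n'}>q\\ j_i\ne0}}F^{r,s}_g[m_1,\dots,m_n,r+j_1,\dots,r+j_{n'}]\prod_{i=1}^{n'}\frac{-r\,y_{j_i}}{j_i(r+j_i)}.
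\end{equation}
By \eqref{eq:dim}, a non-zero term has $\sum m_i+\sum(j_i-q)=s(2g-2+n)$. So there are only finitely many non-zero terms for given $(g,n)$. For $m,m'\ge1$ and key points $o,o'$, put
\[
W^o_m(z_1)=\Res_{z=o}\frac{dz}{z^{m+1}}\int^zB(\cdot,z_1),\qquad E^{o,o'}_{m,m'}=\Res_{z=o'}\frac{dz}{z^{m'+1}}\int^zW^o_m .
\]
The sum in Theorem~\ref{thm:C} is
\begin{equation}\label{eq:graph}
\sum_\Gamma\frac1{|\Aut\,\Gamma|}\sum_{o,\,m}\ \prod_{\text{vertices }v}F^{o(v)}_{g(v)}\bigl[(m_h)_{h\in v}\bigr]\prod_{\text{edges }\{h,h'\}}E^{o(h),o(h')}_{m_h,m_{h'}}\prod_{i=1}^nW^{o(i)}_{m_i}(z_i).
\end{equation}
Here $\Gamma$ runs over stable graphs of type $(g,n)$. The function $o$ assigns a key point to each vertex, and hence to its half-edges and legs. The function $m$ assigns a positive integer to each half-edge and each leg.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Assume first that all key points are tame. Choose disjoint small discs around them, and on each disc replace $dx$ by
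\[
dx_Q=z^{-q-1}(rz^s-Q)\,dz .
\]
For small $Q\ne0$ the centre has type $(-q,q)$, so it is not special. The special points in the disc are then $s$ points $p_\alpha$ of type $(2,1)$, and we take them as key points. By (T2), Theorem~\ref{thm:Eyn} applies for $Q\ne0$. By (T3), the correlators are holomorphic at $Q=0$, where they are the original ones. Below, $\oint$ denotes $\frac1{2\pi\mathrm i}$ times the integral over slightly larger circles.

\emph{Step 1: the bidifferential.} Let $B^0$ be $dz_1dz_2/(z_1-z_2)^2$ when both points lie in the same disc, and zero otherwise. Write $B=B^0+d_1d_2b$ with $b$ holomorphic and symmetric. Denote by $\omega^0_{g,n}$, $W^0_\alpha$ and $E^0_{\alpha\alpha'}$ the objects associated with $B^0$. For holomorphic $f$ we have $\Res_{p_\alpha}f\epsilon_\alpha=\oint fW^0_\alpha$. Hence, for $Q\ne0$ and $z$ outside the circles,
\[
E_{\alpha\alpha'}=E^0_{\alpha\alpha'}+\oint\!\oint b\,W^0_\alpha W^0_{\alpha'},\qquad W_\alpha(u;z)=\oint_{z'}W^0_\alpha(u;z')\int^{z'}B(\cdot,z).
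\]
Insert these expressions in Theorem~\ref{thm:Eyn} and contract all edges that carry $E^0$. We obtain $\omega_{g,n}$ as a sum over stable graphs with $\omega^0_{g(v),n(v)}$ at the vertices. The edges are integrated against $b$, and the legs against $\int^{z'}B(\cdot,z_i)$. This identity persists at $Q=0$. There it becomes \eqref{eq:graph}, provided that $F^o_g[m_1,\dots,m_n]$ is the coefficient of $\prod_iz_i^{-m_i-1}dz_i$ in $\omega^0_{g,n}$ on the disc around $o$.

\emph{Step 2: the vertices.} By tameness, $dy=y_qz^{q-1}dz+d\dot y$ with $\dot y=\sum_{j>q,\,j\ne0}y_jz^j/j$. Consider the family $dy_\varepsilon=y_qz^{q-1}dz+\varepsilon\,d\dot y$. If the disc is small enough, these forms have no zero on the closed punctured disc for $|\varepsilon|\le2$. The form $\dot y\,dx_Q$ is holomorphic on the whole disc, including its centre, because $j>q$. Let $\Phi_Q$ be a primitive of it. For $Q\ne0$ we have the variational formula of \cite{EO07},
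\begin{equation}\label{eq:var}
\partial_\varepsilon\omega^0_{g,n}=-\oint\Phi_Q\,\omega^0_{g,n+1}.
\end{equation}
It also follows from Theorem~\ref{thm:Eyn}. The extra leg on the right carries $-\ms G_\alpha[d\Phi_Q](\psi)=-\psi\,\ms G_\alpha[d\dot y](\psi)$, and forgetting this leg produces $\sum_d\partial_\varepsilon c_{\alpha,d}\,\kappa_d$ at its vertex.

By (T3), formula \eqref{eq:var} persists at $Q=0$, where $\Phi_0=\sum_j r\,y_jz^{r+j}/(j(r+j))$. At $\varepsilon=0$, Theorem~\ref{thm:A} shows that the coefficients of $\omega^0_{g,n}$ are $y_q^{2-2g-n}F_g^{r,s}$. Iterating \eqref{eq:var} gives their Taylor series in $\varepsilon$. This series terminates, and its value at $\varepsilon=1$ is \eqref{eq:Fo}. This proves (1).

\emph{Step 3: arbitrary key points.} For $N\gg0$, a key point of type $(r,q)$ acquires type $(r+N,q-N)$ with $r+N\ge1$. In the coordinate adapted to $z^Ndx$, the residue $y_0$ of $z^{-N}dy$ lies $N-q$ places after the leading coefficient. By Lemma~\ref{lem:poly}, deleting it does not change $\omega^{[N]}_{g,n}$ when $N$ is large. It does not occur in \eqref{eq:graph} either. So part (1) shows that \eqref{eq:graph} computes $\omega^{[N]}_{g,n}$.

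The arguments of $F_g^{r+N,s}$ in the non-zero terms of \eqref{eq:Fo} are bounded independently of $N$. For large $N$, they and $s$ are smaller than $r+N$. By Proposition~\ref{prop:theta}, all these terms are then primary $\Theta^{r+N,s}$-integrals. Finally, $\omega^{[N]}_{g,n}$ is a polynomial in $N\in\Z$ by Lemma~\ref{lem:poly}, and its value at $N=0$ is $\omega_{g,n}$. This proves (2).
\end{proof}

\end{document}
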